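\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\coker}{coker}
\def\QQ{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\Om{\mathscr{O}}
\def\id#1{{\mathfrak{#1}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title{Elliptic curves with cyclotomic division fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
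\keywords{Modular curves, division fields, Eisenstein descent}
\subjclass[2020]{Primary: 11G05, Secondary: 11G18, 11G50}

\begin{abstract}
Let $n$ be a positive integer. A field over which an elliptic curve and all
its $n$-torsion points are defined must contain $\QQ(\mu_n)$. We prove that
for a set of integers $n$ of density one it can never be equal to
$\QQ(\mu_n)$. The same holds for every large squarefree $n$ which is divisible
by $2$ or by $3$. To this end we prove a height bound of Dem'janenko--Manin
type on the modular curve $X(n)$, explicit in $n$, and we verify its rank
hypothesis by comparing many Eisenstein descents with one class number.
\end{abstract}

\maketitle

\section*{Introduction}
Let $E$ be an elliptic curve over a number field, and let $n\ge2$. By the Weil
pairing, the smallest field over which both $E$ and the points of $E[n]$ could
be defined is $\QQ(\mu_n)$. Call $n$ a \emph{cyclotomic level} if this happens
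for some $E$. The integers $n\le5$ are cyclotomic levels, because the modular
curve $X(n)$ has genus zero, and the problem is to decide whether there are
others. Since both the curve $X(n)$ and the field $\QQ(\mu_n)$ vary with $n$,
finiteness theorems for a fixed curve or a fixed degree give no answer.

For prime levels the question was studied by Merel \cite{Mer01}, by means of a
formal immersion at the prime above $p$. His criterion has to be checked one
prime at a time. In this way Merel and Stein \cite{MS01} showed that a prime
cyclotomic level is $2,3,5,13$ or is larger than $1000$, and Rebolledo
\cite{Reb03} excluded $13$. For arbitrary $n$, Gonz\'alez-Jim\'enez and
Lozano-Robledo \cite{GL16} proved that $n\le5$ if one also asks that $E$ be
defined over $\QQ$. Without this restriction, we know of no earlier result that
excludes a set of levels of positive density.

In this article we exclude a set of density one: \emph{the number of cyclotomic
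levels $n\le x$ is $O(x\exp(-c(\log x)^{1/3}))$ for some $c>0$}
(Theorem~\ref{thm:density}). We also prove that \emph{only finitely many
squarefree multiples of $2$ or of $3$ are cyclotomic levels}
(Corollary~\ref{coro:squarefree}). Both statements follow from a criterion that
depends only on $n$ and on the prime divisors of $\#\SL_2(\ZZ/n)$
(Theorem~\ref{thm:main}). The criterion fails for a thin infinite set of
integers, so we do not prove that the set of all cyclotomic levels is finite.

The proof compares two estimates for the height of $j=j(E)$. The method of
Hindry and Silverman \cite{HS99} gives $h(j)\gg n^2\log n$. In the other
direction, an argument of Dem'janenko \cite{Dem66} and Manin \cite{Man69}
bounds the height of the rational points of a curve which has more independent
maps to an abelian variety $A$ than the rank of $A$. We need a version whose
constants do not depend on $A$, and we obtain it with the $G$-function method
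of Bombieri \cite{Bom81}, using auxiliary sections invariant under
$\SL_2(\ZZ/n)$. The outcome is $h(j)\ll n^2\log\log n$, provided that the
Jacobian of $X(n)$ has a quotient of small enough rank over $\QQ(\mu_n)$.

To find such a quotient we use Eisenstein descent, as in Mazur \cite{Maz77} and,
in level $p^2$, Gross and Lubin \cite{GrL86}. A descent at a prime $\ell$
succeeds unless the class group of $\QQ(\mu_n)$ has very large $\ell$-rank. We
cannot rule this out for any given $\ell$. However, for most $n$ the class
number is too small for it to happen at all the available primes at once.

The first section describes the quotients of the Jacobian that we use and
proves the lower bound for the height. The second one contains the upper bound,
and the third one the descents. The main theorems are deduced in the fourth
section, and the last section lists some families of levels.

\section{The modular curve of level $n$}
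\noindent{\bf Notations and conventions:} we take $n\ge7$, and we write
\[
K=\QQ(\mu_n),\qquad d=\varphi(n),\qquad
\psi(n)=n\prod_{p\mid n}\Bigl(1+\frac1p\Bigr),\qquad
\theta(n)=\frac{\psi(n)}{\varphi(n)} .
\]
Recall that $\psi(n)\ll n\log\log n$ and $1\le\theta(n)\ll(\log\log n)^2$. The
letters $p$ and $\ell$ denote primes. The absolute values $|\cdot|_v$ of a
number field $L$ extend the usual ones of $\QQ$, and
$w_v=[L_v:\QQ_v]/[L:\QQ]$. The Weil height $h(\alpha)=\sum_v
w_v\log^+|\alpha|_v$ is written $h_0+h_\infty$, where $h_0$ is the sum over the
finite places.

\subsection{Definition}
Let $X=X(n)$ be the smooth projective curve over $K$ whose function field
consists of the modular functions for $\Gamma(n)$ with Fourier coefficients in
$K$. We expand them at the cusp $\infty$ in $t=e^{2\pi i\tau/n}$, and put
$q=t^n$. The group $G=\SL_2(\ZZ/n)/\pm1$ acts on $X$ over $K$, with quotient
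the $j$-line. The ramification indices above $j=0,1728,\infty$ are $3,2,n$. An
elliptic curve $E/K$ with $E[n]\subset E(K)$ gives a point $P\in X(K)$ with
$j(P)=j(E)$.

Let $J$ be the Jacobian of $X$. For an embedding $\Qb\hookrightarrow\CC_\ell$
and $\omega\in H^0(X_{\Qb},\Omega^1)$, let
$\log_\omega:J(\CC_\ell)\to\CC_\ell$ be the abelian logarithm. It is a
homomorphism, it is linear in $\omega$, and it is compatible with homomorphisms
of abelian varieties.

\begin{definition}
A differential $\omega$ \emph{annihilates} a point $P\in X(\Qb)$ if
$\log_\omega((P)-(\infty))=0$ for all $\ell$ and all embeddings
$\Qb\hookrightarrow\CC_\ell$.
\end{definition}

By the Manin--Drinfeld theorem, $\infty$ may be replaced here by any cusp.

\subsection{Newforms and quotients of the Jacobian}
The substitution $\tau\mapsto p\tau$ identifies $S_2(\Gamma(p))$ with
$S_2(\Gamma_0(p^2)\cap\Gamma_1(p))$ (see for instance \cite[\S1.3]{KP16}). We
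say that a newform $g$ has \emph{principal level $p$} if it occurs in the
latter space. Let $k_g\subset\Qb$ be its coefficient field and $A_g/\QQ$ its
abelian variety, chosen in its isogeny class so that the ring of integers of
$k_g$ acts on it. It has good reduction outside $p$. Put
\[
r(g)=\dim_{k_g}A_g(K)\otimes\QQ .
\]
We say that $g$ has \emph{no self-twist} if no nontrivial Dirichlet character
fixes its automorphic representation under twisting.

\begin{prop}\label{prop:relations}
Let $p\mid n$, let $g$ be a newform of principal level $p$ with no self-twist,
and let $P\in X(K)$. There is a $G$-stable subspace
$W\subset H^0(X_{\Qb},\Omega^1)$ with
\[
\dim W\ge\Bigl(1-\frac2{p+1}\Bigr)\psi(n),
\]
and a subspace $U\subset W$ of codimension at most $r(g)$ which annihilates $P$.
\end{prop}

\begin{proof}
Let $\omega_g\ne0$ be an invariant differential of $A_g$ over $\Qb$ on which
$k_g$ acts through its inclusion in $\Qb$. Put $H=\Hom_K(J,A_g)\otimes\QQ$, and
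let $W$ be the image of
\[
H\otimes_{k_g}\Qb\longrightarrow H^0(X_{\Qb},\Omega^1),\qquad
\phi\otimes1\longmapsto\phi^*\omega_g .
\]
It is stable under $G$. The map $H\to A_g(K)\otimes\QQ$ given by
$\phi\mapsto\phi((P)-(\infty))$ is $k_g$-linear, so its kernel has codimension
at most $r(g)$. We let $U$ be the span of the image of this kernel.

To compute $\dim W$, regard $X$ as a scheme over $\QQ$. It is then the modular
curve of the principal congruence subgroup
$\mathcal K(n)\subset\GL_2(\widehat\ZZ)$. It has $d$ geometric components, and
its Jacobian is the Weil restriction of $J$. On this curve the pull-backs of
$\omega_g$ span $\pi^{\mathcal K(n)}$, where $\pi=\otimes\pi_\ell$ is the finite
part of the automorphic representation attached to $(A_g,\omega_g)$
\cite[\S3.2]{YZZ13}. The space $W$ is the restriction of $\pi^{\mathcal K(n)}$
to one component. The characteristic function of this component is the average
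of the functions $\chi\circ\det$, with $\chi$ a character modulo $n$. Since the
representations $\pi\otimes\chi$ are pairwise distinct, the restriction is
injective.

Finally, let $\ell^k\,\|\,n$. If $\ell\ne p$, then $\pi_\ell$ is an unramified
principal series, and its vectors of principal level $\ell^k$ form a space of
dimension $\ell^{k-1}(\ell+1)$. The representation $\pi_p$ has depth zero, and
the corresponding dimension is at least $p^{k-1}(p+1)-2$ \cite{Cas73}.
\end{proof}

\subsection{A lower bound for the height}
\begin{prop}\label{prop:lower}
Let $n$ be sufficiently large and let $E/K$ be an elliptic curve with
$E[n]\subset E(K)$. Then its invariant $j$ satisfies
\[
h(j)\gg n^2\log n\qquad\text{and}\qquad h_\infty(j)\ll h(j)/n ,
\]
with absolute implied constants.
\end{prop}

\begin{proof}
Let $\lambda_v$ be the N\'eron local heights of $E$. Put $\epsilon_v=1$ if $v$
is archimedean and $\epsilon_v=0$ otherwise, and let
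$J_v=\max(\epsilon_v,\log|j|_v)$. We use two estimates from \cite{HS88,HS99}
(see also \cite{Pet06}), in which $c,C>0$ are absolute.
\begin{itemize}
\item For any $N$ distinct points $Q_1,\dots,Q_N$,
\[
\sum_{i\ne k}\lambda_v(Q_i-Q_k)\ge-\frac N{12}\log^+|j|_v-\epsilon_vCN\log 2N .
\]
\item If $J_v>0$, the complex or the Tate uniformization gives a homomorphism
$E(\overline{K}_v)\to(\RR/\ZZ)^2$ such that $\lambda_v(Q)\ge cJ_v$ for every
$Q\ne0$ whose two coordinates are within $1/24$ of $0$.
\end{itemize}
Fix a place $v$ with $J_v>0$. Some square of side $1/24$ contains the images of
$N\ge n^2/576$ points of $E[n]$. Their differences have canonical height zero.
Using the second estimate at $v$ and the first one at all other places, we get
\begin{equation}\label{eq:oneplace}
w_vJ_v\ll\frac{h(j)+\log n}{n^2}.
\end{equation}

At an archimedean place $w_vJ_v\ge2/d$, so $h(j)\gg n$ and the term $\log n$ in
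\eqref{eq:oneplace} can be dropped. Adding over the $d/2$ archimedean places
gives $h_\infty(j)\ll h(j)/n$. There are at most
$\sum_{p\mid n}d/(p-1)\ll n\log n$ places dividing $n$, and they contribute
$O(h(j)(\log n)/n)$ to $h(j)$. Hence $j$ has a pole at a finite place
$v\nmid n$. The Tate parameter at $v$ is an $n$-th power in an extension of
$K_v$ of degree at most two, so the pole has order at least $n/2$. The residue
field contains $\mu_n$, so it has more than $n$ elements. Therefore
$w_vJ_v\ge\frac n{2d}\log n\ge\frac12\log n$, and \eqref{eq:oneplace} gives the
first assertion.
\end{proof}

\section{An upper bound for the height}
\begin{thm}\label{thm:height}
Let $W\subset H^0(X_{\Qb},\Omega^1)$ be a $G$-stable subspace, and let
$P\in X(\Qb)$ have $j=j(P)\notin\{0,1728,\infty\}$. Suppose that a subspace
$U\subset W$ of codimension $\rho$ annihilates $P$. Then, for $0<\delta<1$,
\[
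(1-\delta)\,h_0(j)\le\Bigl(\frac{\rho+1}{\dim W+1}+\delta\Bigr)h(j)
+\frac{C(\rho+1)n}{\delta},
\]
where $C$ is an absolute constant.
\end{thm}

The proof takes up this section. It involves a degree $D$ which tends to
infinity and an order of derivation $k$. In this section the constants implied
by $O(\cdot)$ may depend on all the data except $D$, $k$ and the auxiliary
section. The letter $C$ always denotes an absolute constant.

\subsection{The connection}
Put $x=1/j$, $\xi=x(P)$ and $\beta=x(1-1728x)$. Note that
$\ZZ[[x]]=\ZZ[[q]]$. Let $\mathcal R$ be the ring of functions on $X_{\Qb}$
which are regular outside $j=0$, so that $\mathcal R^G=\Qb[x]$. Let
\[
V=\Qb\oplus W,\qquad m=\dim V,\qquad \mathcal M=(\mathcal R\otimes V)^G,
\]
where $G$ acts trivially on the first summand of $V$. By Galois descent,
$\mathcal M$ is a free $\Qb[x]$-module of rank $m$. Fix a basis $e_1,\dots,e_m$
of it, and a basis $\{\omega_i\}$ of $W$. Let $F_i\in t\Qb[[t]]$ be the formal
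primitive of $\omega_i$. For a section $s=f_0+\sum f_i\otimes\omega_i$, whose
\emph{coordinates} $f_i$ are rational functions, define
\[
\partial s=\frac{df_0+\sum f_i\omega_i}{dx}+\sum\frac{df_i}{dx}\otimes\omega_i,
\qquad R_s=f_0+\sum f_iF_i .
\]
Then $\partial$ commutes with $G$, and $R_{\partial s}=dR_s/dx$. If
$s\in\mathcal M$, the series $R_s$ is invariant under $\tau\mapsto\tau+1$, so it
lies in $\Qb[[x]]$.

The vector field $\beta\,d/dx$ on $X$ is regular outside $j=0$, where it has
double poles. Hence $\beta\partial$ preserves $\mathcal M$ and increases the
order of the poles by at most $3$. As
$\beta^{k+1}\partial^{k+1}=(\beta\partial-k\beta')\beta^k\partial^k$, the
operator
\[
s\longmapsto s^{[k]}=\frac{\beta^k\partial^ks}{k!}
\]
preserves $\mathcal M$ and increases the order of the poles by at most $3k$.

Let $L$ be a number field over which $P$, $U$, the $\omega_i$ and the $e_i$ are
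defined. An element of $\mathcal R$ times a power of the Eisenstein series $E_4$
is a modular form, so its expansion has bounded denominators
\cite[Theorem 3.52]{Shi71}. After scaling, we may assume that the coordinates of
the $e_i$ and the series $t\,dF_i/dt$ lie in $\Om_L[[t]]$. The \emph{size} of a
polynomial over $L$ is the largest absolute value of a conjugate of one of its
coefficients.

\begin{lemma}\label{lemma:derivatives}
Let $s=\sum Q_ie_i$, where the $Q_i\in\Om_L[x]$ have degree less than $D$ and
size at most $B$. Write $s^{[k]}=\sum Q_{k,i}e_i$. Then:
\begin{enumerate}
\item $\deg Q_{k,i}\le D+k+O(1)$;
\item $N_0\,n^{2k}\lcm(1,\dots,k)\,Q_{k,i}\in\Om_L[x]$, for a positive integer
$N_0=O(1)$;
\item the size of $Q_{k,i}$ is $O(4000^{D+k}B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The poles of $s^{[k]}$ have order at most $3(D+k)+O(1)$, so (1) follows from
Cramer's rule.

For (2), put $\nabla_k=\frac{x^k}{k!}(d/dx)^k$. This operator extracts the
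coefficient of $z^k$ after the substitution $x\mapsto x(1+z)$. The substitution
sends $q$ to $q(1+zu)$ with $u\in\ZZ[[x,z]]$, and hence $t^\nu$ to
$t^\nu(1+zu)^{\nu/n}$. We have
\[
n^{2i}\binom{\nu/n}{i}\in\ZZ,\qquad
\frac1\nu\binom{\nu/n}{i}=\frac1{ni}\binom{\nu/n-1}{i-1}\quad(i,\nu\ge1).
\]
Therefore $n^{2l}\nabla_l$ preserves $\Om_L[[t]]$, and
$n^{2l}\lcm(1,\dots,l)\nabla_lF_i\in\Om_L[[t]]$ for $l\ge1$. Up to the factor
$(1-1728x)^k$, the coordinates of $s^{[k]}$ are
\[
\nabla_kf_0+\sum_{i\ge1}\sum_{l=1}^k\nabla_{k-l}f_i\cdot\nabla_lF_i
\qquad\text{and}\qquad\nabla_kf_i\quad(i\ge1).
\]
So they become integral after multiplication by $n^{2k}\lcm(1,\dots,k)$. By
Cramer's rule the same is true of $\det(e_1,\dots,e_m)\,Q_{k,i}$. At a finite
place the Gauss norm is multiplicative on series with bounded coefficients, and
a polynomial in $x$ has the same Gauss norm as its $t$-expansion. We may thus
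take for $N_0$ any positive integer divisible by a nonzero coefficient of
$\det(e_1,\dots,e_m)$.

For (3), fix a complex embedding of $L$. In the basis $\{e_i\}$ the connection
is singular only at $x=0,1/1728,\infty$. On each closed disc of radius $1/2$
centered on the circle $|x|=1$ it has a horizontal frame, and the transition
matrices and their inverses can be bounded uniformly. In this frame $\partial$
is $d/dx$. Cauchy's inequality gives
$|Q_{k,i}(x)|=O((2\cdot1729)^k(3/2)^DB)$ for $|x|=1$, which bounds the
coefficients.
\end{proof}

\subsection{The auxiliary section}
Put $M=\lfloor(1-\delta)mD\rfloor$.

\begin{lemma}\label{lemma:siegel}
For $D$ large there is a nonzero $s=\sum Q_ie_i$ with $R_s\equiv0\bmod x^M$,
where the $Q_i\in\Om_L[x]$ have degree less than $D$ and size at most
$B=\exp(4nM/\delta)$.
\end{lemma}

\begin{proof}
The coefficient of $x^\nu$ in $R_{e_i}$ becomes integral after multiplication
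by $\lcm(1,\dots,n\nu)\le e^{2n\nu}$. The vector $Y=(R_{e_i})$ solves a system
$\beta Y'=\mathcal AY$ with $\mathcal A$ a matrix of polynomials. The
singularity at $0$ is regular, so every conjugate of $Y$ converges for
$|x|<1/1728$, and its $\nu$-th coefficient is $O(2000^\nu)$. We must therefore
solve $M$ linear equations in $mD$ unknowns, whose coefficients lie in $\Om_L$
and have size $B_0=O(e^{(2n+8)M})$. Siegel's lemma \cite[Chapter I]{Lan66} gives
a nonzero solution of size $O((DB_0)^{M/(mD-M)})$, and $M/(mD-M)\le1/\delta$.
\end{proof}

\subsection{The zero estimate}
Fix $s$ as in Lemma~\ref{lemma:siegel}. Let $W'\subset W$ be the smallest
subspace with $s\in\mathcal R\otimes(\Qb\oplus W')$. It is $G$-stable. Put
$V'=\Qb\oplus W'$ and $m'=\dim V'$.

\begin{lemma}\label{lemma:zero}
There are integers $k_1,\dots,k_{m'}\ge0$ with $\sum k_i\le\delta mD+O(1)$ such
that the vectors $s^{[k_i]}(P)$ form a basis of $V'$.
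\end{lemma}

\begin{proof}
Write $s=f_0+\sum f_i\otimes\omega_i'$ in a basis of $W'$. By minimality, the
$f_i$ with $i\ge1$ are linearly independent over the constants. Near $P$
consider the functions
\[
\phi_0=f_0+\sum f_i\int_P\omega_i',\qquad \phi_i=f_i\quad(i\ge1).
\]
We claim that they are linearly independent. This is clear if $W'=0$.
Otherwise a relation would involve $\phi_0$, so $\sum f_i\int_P\omega_i'$ would
be a rational function. Continuing it along a loop $\gamma$ in $X(\CC)$ gives
$\sum f_i\int_\gamma\omega'_i=0$. All the periods of the $\omega_i'$ would then
vanish, which is impossible.

Let $\Delta\in\mathcal R$ be the determinant of the coordinates in $V'$ of
$s,\beta\partial s,\dots,(\beta\partial)^{m'-1}s$. Near $P$ it is a power of
$\beta$ times the Wronskian of the $\phi_i$, so it is not zero. Since $G$ acts
on $\Delta$ through a character, its divisor is $G$-invariant. Its poles lie
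above $j=0$ and have order at most $3mD+O(1)$. At the cusp $\infty$, a row
operation replaces the first coordinates by the series $(\beta\,d/dx)^kR_s$, so
$\ord_\infty\Delta\ge nM$. The orbit of $P$ has $\#G$ points, and there are
$\#G/n$ cusps and $\#G/3$ points above $j=0$. Comparing zeros and poles we get
\[
\ord_P\Delta\le mD-M+O(1)=\delta mD+O(1).
\]

Let $k_1<\dots<k_{m'}$ be the orders of vanishing at $P$ of the nonzero linear
combinations of the $\phi_i$. The Wronskian has order $\sum(k_i-i+1)$, which
gives the bound. The matrix of the $k_i$-th derivatives of
$\phi_0,\dots,\phi_{m'-1}$ at $P$ is invertible, and its rows are the vectors
$(\partial^{k_i}s)(P)$.
\end{proof}

\subsection{The product formula}
\begin{proof}[Proof of Theorem~\ref{thm:height}]
Fix coordinates $y_0,\dots,y_\rho$ on $V/U=\Qb\oplus W/U$, defined over $L$,
with $y_0$ the coordinate of the first summand and the others coordinates of
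the second. Among the sections $s^{[k_i]}$ choose $s_1,\dots,s_e$ whose values
at $P$ form a basis of the image of $V'$ in $V/U$. Thus $e\le\rho+1$, and after
renumbering $s_i=s^{[k_i]}$. Let $\Theta\in L$ be a nonzero $e\times e$ minor of
the matrix $(y_l(s_i(P)))$. The span of the rows contains $(1,0,\dots,0)$, so
all $e\times e$ minors which do not involve $y_0$ are zero.

Put $B_{i,v}=|N_0n^{2k_i}\lcm(1,\dots,k_i)|_v^{-1}\ge1$ if $v$ is finite, and
$B_{i,v}=5000^{D+k_i}B$ if $v$ is archimedean. By
Lemma~\ref{lemma:derivatives},
\begin{equation}\label{eq:trivial}
|\Theta|_v\le c_v\prod_{i=1}^eB_{i,v}\max(1,|\xi|_v)^{D+k_i+O(1)},
\end{equation}
where $c_v$ does not depend on $D$ and is $1$ for almost all $v$.

We improve this bound at the finite places with $|\xi|_v<1$. Extend $v$ to
$\Qb$. Evaluation of Fourier expansions identifies the open disc $|t|_v<1$ with
a neighborhood of $\infty$ in $X(\CC_v)$; write $P_t$ for the point with
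parameter $t$. On an open disc the abelian logarithm is given by the formal
primitive \cite[\S3]{KRZ16}, that is,
$\log_{\omega_i}((P_t)-(\infty))=F_i(t)$. There is a $t$ in the disc with
$x(P_t)=\xi$, and then $P=\gamma P_t$ for some $\gamma\in G$. Consider the
linear form on $V$ given by
\[
\Lambda_v(c+\omega)=c+\log_\omega((P)-(\gamma\infty)).
\]
It vanishes on $U$, so it is $y_0$ plus a combination of $y_1,\dots,y_\rho$.
Since $s_i$ is $G$-invariant, $\Lambda_v(s_i(P))=R_{s_i}(\xi)$.

Write $R_s=\sum_{\nu\ge M}r_\nu x^\nu$. As $\lcm(1,\dots,n\nu)\,r_\nu$ is
integral, $|r_\nu|_v\le n\nu$. From
\[
R_{s^{[k]}}=(1-1728x)^k\sum_{\nu\ge M}\binom\nu kr_\nu x^\nu
\]
we get $|\Lambda_v(s_i(P))|_v\le nM|\xi|_v^M$ for $D$ large. Replacing the
column $y_0$ by $\Lambda_v$ does not change $\Theta$, because the minors without
$y_0$ vanish. Therefore
\begin{equation}\label{eq:small}
|\Theta|_v\le c_v\,nM\,|\xi|_v^M\prod_{i=1}^eB_{i,v}.
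\end{equation}

Insert \eqref{eq:small} at these places, and \eqref{eq:trivial} at the others,
in the product formula for $\Theta$. Since $h(\xi)=h(j)$, we obtain
\[
Mh_0(j)\le\Bigl(eD+\sum k_i\Bigr)h(j)+\frac{4enM}\delta
+C\Bigl(eD+\log n\sum k_i\Bigr)+O(\log D).
\]
Divide by $mD$, apply Lemma~\ref{lemma:zero} and let $D\to\infty$.
\end{proof}

\begin{rem}
The heights of $U$ and $W$ and the field $L$ only enter through terms which
disappear as $D\to\infty$. This matters below, where we have no information on
the newform that provides the relations beyond its level.
\end{rem}

\section{Eisenstein descent}
\subsection{Residually reducible newforms}
Let $\varpi_\ell$ denote the cyclotomic character modulo $\ell$.

\begin{lemma}\label{lemma:eisenstein}
Let $p\ge17$, and let $\ell\ge5$ be a prime dividing $p(p^2-1)$. There is a
newform $g$ of principal level $p$ with no self-twist, and a prime
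$\id l\mid\ell$ of $k_g$, such that:
\begin{enumerate}
\item if $\ell\ne p$, the semisimplification of $A_g[\id l]$ is
$1\oplus\varpi_\ell$;
\item if $\ell=p$, the semisimplification of $A_g[\id l]$ is trivial over
$\QQ(\mu_p)$, and $A_g$ acquires good reduction over a tame extension of
$\QQ_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The only possible self-twist of a newform of principal level $p$ is by the
quadratic character $\chi_p$ of conductor $p$.

Suppose $\ell\ne p$. The divisor $(0)-(\infty)$ gives a rational point of order
$(p^2-1)/24$ on $J_0(p^2)$ \cite{Lin97}. Hence, for some $g$ with trivial
character and some $\id l\mid\ell$, the representation $A_g[\id l]$ has a
trivial constituent. The other constituent is the determinant $\varpi_\ell$. The
pair $\{1,\varpi_\ell\}$ is not stable under multiplication by $\chi_p$, so $g$
has no self-twist.

Suppose $\ell=p$. Take the model of $X(p)$ over $\QQ$ given by the functions
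with rational Fourier coefficients. The automorphism $u:\tau\mapsto\tau+1$ fixes
$(p-1)/2$ cusps. They are rational, and the diamond operators
$\FF_p^\times/\pm1$ permute them simply transitively. Their differences generate
a finite group $\mathcal C$ of rational points of the Jacobian. If the divisor
of a function $f$ is supported on these cusps, then $f\circ u=\zeta f$ with
$\zeta\in\mu_p$. As $u$ acts faithfully on the tangent line at each of them,
$\zeta$ determines the divisor of $f$ modulo $p$. So the principal divisors span
at most a line modulo $p$, and all even characters
$\chi:\FF_p^\times\to\FF_p^\times$, with at most two exceptions (one of them
trivial), occur in $\mathcal C/p\mathcal C$.

Each $\chi$ that occurs gives a newform $g$ and a prime $\id l\mid p$ such that
$A_g[\id l]$ has a trivial constituent and determinant $\chi^{\pm1}\varpi_p$.
There are at least $8$ even characters, so we can choose $\chi$ such that
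neither $\chi\varpi_p$ nor $\chi^{-1}\varpi_p$ lies in
$\{\chi_p,\varpi_p,\varpi_p^{-1}\}$. Then $g$ has no self-twist. Its component
at $p$ is not a twist of the Steinberg representation either, since in that
case the two constituents would have ratio $\varpi_p^{\pm1}$ on inertia. Being
of depth zero, this component corresponds to a tame representation with finite
image on inertia. The last assertion follows from local-global compatibility
\cite{Car86}.
\end{proof}

\subsection{Bounds for the rank}
For an odd prime $\ell$, let $c_\ell$ be the dimension of $\Cl(K)/\ell$, and
$c_\ell^-$ that of its minus part for complex conjugation.

\begin{prop}\label{prop:descent}
Let $p\mid n$, and let $p$, $\ell$ and $g$ be as in
Lemma~\ref{lemma:eisenstein}. With absolute implied constants:
\begin{enumerate}
\item if $\ell\nmid n$, then $r(g)\le d/2+2c_\ell+O(d/p)$;
\item if $\ell=p$, then $r(g)\le d/2+4c_p^-+O(d/p)$.
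\end{enumerate}
\end{prop}

\begin{proof}
Let $A=A_g$, and let $\sigma\le d/(p-1)$ be the number of primes of $K$ above
$p$. Let $\eta$ generate a positive power of $\id l$, and write
$|N_{k_g/\QQ}\eta|=\ell^u$. Then $A(K)/\eta A(K)$ has order at least
$\ell^{ur(g)}$. Over $\QQ(\mu_p)$ the endomorphism $\eta$ is a composition of
$2u$ isogenies $\phi_i:A_i\to A_{i+1}$ of degree $\ell$. If $S_i$ denotes the
image of the Kummer map $A_{i+1}(K)\to H^1(K,\ker\phi_i)$, then
\begin{equation}\label{eq:descent}
u\,r(g)\le\sum_{i=1}^{2u}\dim S_i .
\end{equation}
The classes in $S_i$ are unramified outside $\ell p$.

\smallskip
(1) Half of the kernels are $\ZZ/\ell$ and half are $\mu_\ell$. At the primes
above $\ell$ the varieties have good reduction and $K$ is unramified. By
\cite{Ray74}, the kernels extend there to the group schemes $\ZZ/\ell$ and
$\mu_\ell$, and the classes in $S_i$ come from flat cohomology. In the first
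case $S_i$ consists of characters unramified outside $p$, so
$\dim S_i\le c_\ell+\sigma$. In the second case it consists of elements of
$K^\times/K^{\times\ell}$ whose valuations outside $p$ are divisible by $\ell$,
so $\dim S_i\le d/2+c_\ell+\sigma$. Now use \eqref{eq:descent}.

\smallskip
(2) All kernels are isomorphic to $\mu_p$ over $\QQ(\mu_p)$. So $S_i$ lies in
the subgroup $Z\subset K^\times/K^{\times p}$ of the elements whose valuations
outside $p$ are divisible by $p$. For $\id p\mid p$, let
$L_{i,\id p}\subset K_{\id p}^\times/K_{\id p}^{\times p}$ be the image of the
local Kummer map, and put $L_i=\bigoplus_{\id p}L_{i,\id p}$.

We claim that $L_{i,\id p}$ is the image of a group of higher units
$1+\id p^k$. Let $K'/K_{\id p}$ be a totally ramified extension, of degree $e$
prime to $p$, over which $A$ has good reduction. Over $K'$ the Kummer image is
the flat cohomology of a group scheme of order $p$ with generic fiber $\mu_p$.
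By \cite{Rob73} this is the image of $1+\id p'^{\,k'}$ for some $k'\ge1$.
Restriction to $K'$ is injective on $H^1(K_{\id p},A_i)[p]$, so $L_{i,\id p}$ is
the inverse image of this group. Taking norms, we see that it is the image of
$1+\id p^k$ with $k=\lceil k'/e\rceil$. Since $\phi_i$ is defined over
$\QQ(\mu_p)$, the same $k$ works for all $\id p$. In particular $L_i$ is stable
under complex conjugation.

Write $n=p^fn'$ with $p\nmid n'$. Let $\zeta$ be a primitive $p^f$-th root of
unity. Then $\zeta-\zeta^{-1}$ is a uniformizer at every $\id p$, and complex
conjugation changes its sign. The graded pieces of $L_i$ for the unit filtration
are a copy of $\ZZ[\mu_{n'}]/p$ for each $\nu$ prime to $p$ with $k\le\nu<p^f$,
and a last piece of dimension at most $\sigma$. On the $\nu$-th piece, complex
conjugation acts as $(-1)^\nu$ times its action on $\ZZ[\mu_{n'}]/p$. The sum of
these signs is at most $2$ in absolute value, and $\varphi(n')\le d/(p-1)$.
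Hence
\[
\dim L_i^+\le\tfrac12\dim L_i+O(d/p).
\]

The group $Z$ is an extension of $\Cl(\Om_K[1/p])[p]$ by
$\Om_K[1/p]^\times\otimes\FF_p$, so $\dim Z^-\le c_p^-+\sigma+1$. An element of
$Z^+$ which is a $p$-th power at every $\id p$ defines an unramified extension
of $K$. By Kummer duality such elements form a space of dimension at most
$c_p^-$. Applying these bounds to the two eigenspaces of the inverse image of
$L_i$ in $Z$, we find
\[
\dim S_i\le\tfrac12\dim L_i+2c_p^-+O(d/p).
\]

It remains to add up the dimensions of the $L_i$. The quotient
$\#\coker/\#\ker$ of an isogeny on $(K\otimes\QQ_p)$-points is multiplicative.
For $\eta$ it equals $p^{ud}$, because the Lie algebra of $A$ is one-dimensional
over $k_g$. So $\sum_i\dim L_i=ud+2u\sigma$, and \eqref{eq:descent} gives the
result.
\end{proof}

\subsection{Comparison with the class number}
\begin{definition}\label{def:index}
Let $a$ be the product of the primes dividing $n$. Let $b$ be the product of the
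primes which do not divide $n$ but divide $p^2-1$ for some $p\mid n$. The
\emph{Eisenstein index} of $n$ is
\[
I(n)=(2\theta(n)-1)\,\frac{\log\max(a^2,\,ab^2)}{\log n}.
\]
\end{definition}

\begin{prop}\label{prop:smallrank}
For every $\kappa>0$ there is an $\varepsilon\in(0,1/4)$ with the following
property. If $n$ is large enough and $I(n)\ge4+\kappa$, then there are a prime
$p\mid n$ with $p\ge8/\varepsilon$ and a newform $g$ of principal level $p$,
with no self-twist, such that $r(g)\le(1-\varepsilon)\psi(n)$.
\end{prop}

\begin{proof}
Choose $\varepsilon>0$ with $(1-4\varepsilon)(4+\kappa)>4$. Choose
$p_0\ge\max(17,8/\varepsilon)$ such that the error terms in
Proposition~\ref{prop:descent} are at most $\varepsilon d$ for $p\ge p_0$.
Suppose that the conclusion fails, and put
\[
T=(1-4\varepsilon)(2\theta(n)-1)\frac d8 .
\]
Since $\theta(n)\ge1$, we have $(1-2\varepsilon)\psi(n)-d/2\ge4T$. For each
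$p\mid n$ with $p\ge p_0$, Proposition~\ref{prop:descent} then gives
$c_p^-\ge T$, and also $c_\ell\ge2T$ for every prime $\ell\nmid6n$ dividing
$p^2-1$. The prime factors of $ab$ not accounted for in this way are at most
$p_0+1$. Therefore the class number $h_K$ and the relative class number $h_K^-$
satisfy
\[
\log h_K\ge T\bigl(\log(ab^2)-O_\kappa(1)\bigr),\qquad
\log h_K^-\ge T\bigl(\log a-O_\kappa(1)\bigr).
\]

On the other hand,
\[
\log h_K\le\frac d2\log n+O(d\log\log n),\qquad
\log h_K^-\le\frac d4\log n+O(d\log\log n).
\]
The first bound follows from \cite[Theorem 6.5]{Len92}, because the discriminant
of $K$ is at most $n^d$ in absolute value. The second one follows from the
analytic formula for $h_K^-$ and the estimate $|B_{1,\chi}|\ll\sqrt n\log n$ for
the $d/2$ odd characters of $K$. Together these inequalities give
$(1-4\varepsilon)I(n)\le4+o(1)$, a contradiction.
\end{proof}

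\section{Cyclotomic levels}
\subsection{The criterion}
\begin{thm}\label{thm:main}
Let $\kappa>0$. If $n$ is large enough in terms of $\kappa$ and
$I(n)\ge4+\kappa$, then no elliptic curve $E$ over $\QQ(\mu_n)$ satisfies
$E[n]\subset E(\QQ(\mu_n))$.
\end{thm}

\begin{proof}
Suppose that $E$ exists, and let $P\in X(K)$ be a corresponding point. By
Proposition~\ref{prop:lower}, $j\ne0,1728$. Take $\varepsilon$, $p$ and $g$ as
in Proposition~\ref{prop:smallrank}. Proposition~\ref{prop:relations} gives a
space $W$ of dimension at least $(1-\varepsilon/4)\psi(n)$, and a subspace of
codimension $\rho\le(1-\varepsilon)\psi(n)$ which annihilates $P$. Thus
\[
\frac{\rho+1}{\dim W+1}\le1-\frac{3\varepsilon}4+O\Bigl(\frac1n\Bigr).
\]
By Proposition~\ref{prop:lower}, $h_0(j)=(1-O(1/n))h(j)$. Theorem~\ref{thm:height}
with $\delta=\varepsilon/4$ now gives
\[
\Bigl(\frac\varepsilon4-O\Bigl(\frac1n\Bigr)\Bigr)h(j)
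\ll\frac{n\psi(n)}\varepsilon\ll\frac{n^2\log\log n}{\varepsilon}.
\]
For $n$ large this contradicts the bound $h(j)\gg n^2\log n$.
\end{proof}

\begin{coro}\label{coro:squarefree}
Only finitely many squarefree integers divisible by $2$ or by $3$ are cyclotomic
levels.
\end{coro}

\begin{proof}
For these integers $a=n$ and $\theta(n)\ge2$, so $I(n)\ge6$.
\end{proof}

\subsection{Almost all levels}
\begin{thm}\label{thm:density}
There is a constant $c>0$ such that the number of cyclotomic levels $n\le x$ is
\[
O\bigl(x\exp(-c(\log x)^{1/3})\bigr).
\]
\end{thm}

\begin{proof}
Put $\mathcal L=\log x$, $y=\exp(\mathcal L^{2/3})$ and
$z=\exp(\mathcal L^{1/3})$. For $n\le x$, let $n_1$ be the product of the primes
$p>y$ dividing $n$, and let $F=\prod_{p\mid n_1}(p^2-1)$. We discard the
integers $n\le x^{0.99}$, and those for which one of the following holds:
\begin{enumerate}
\item the $y$-smooth part of $n$ exceeds $x^{0.01}$;
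\item for some $p\mid n_1$, the $z$-smooth part of $p-1$ or of $p+1$ exceeds
$y^{0.01}$;
\item $\ell^2\mid nF$ for some prime $\ell>z$.
\end{enumerate}

By Rankin's method, the sum of $1/k$ over the $Y$-smooth integers $k>H$ is
$O(H^{-1/\log Y}\log Y)$. Also, the sum of $1/p$ over the primes $p\le x$ with
$p\equiv\pm1\bmod k$ is trivially $O(\mathcal L/k)$. So the conditions (1) and
(2) discard $O(x\mathcal L^2\exp(-0.01\mathcal L^{1/3}))$ integers. In case (3),
$n$ is divisible by $\ell^2$, or by a prime congruent to $\pm1$ modulo $\ell^2$,
or by two distinct primes congruent to $0$ or $\pm1$ modulo $\ell$. This happens
for $O(x\mathcal L^2/\ell^2)$ integers, so condition (3) discards
$O(x\mathcal L^2/z)$ of them.

For the remaining $n$ we have $a\ge n_1\ge x^{0.98}$, by (1) and (3). The integer
$n_1$ has at most $\mathcal L^{1/3}$ prime factors, so by (2) the $z$-smooth
part of $F$ is at most $x^{0.02}$. By (3) the rest of $F$ is squarefree and
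prime to $n$, and hence divides $b$. Thus $b\ge\frac12n_1^2x^{-0.02}$ and
$ab^2\ge\frac14x^{4.86}$. For $x$ large this gives $I(n)\ge4.5$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\section{Examples}
Table~\ref{table:index} lists some families of integers. The second column gives
the behavior of the Eisenstein index along the family, as computed from
Definition~\ref{def:index}. The last column says whether
Theorem~\ref{thm:main} excludes all the large members. For $n=k!$ we have used
that $\log a\sim k$, $\log n\sim k\log k$ and $\theta(n)\gg(\log k)^2$.

\begin{table}[h]
\begin{tabular}{||l||c|c||}
\hline
Family & $I(n)$ & Excluded\\
\hline
primes $p$ with $(p^2-1)/24$ squarefree & $5+o(1)$ & yes\\
\hline
squarefree multiples of $3$ & $\ge6$ & yes\\
\hline
even $n$ with $a\ge\sqrt n$ & $\ge5$ & yes\\
\hline
factorials & $\to\infty$ & yes\\
\hline
powers of a fixed integer & $\to0$ & not by this criterion\\
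\hline
\end{tabular}
\caption{The Eisenstein index in some families}
\label{table:index}
\end{table}

\begin{rem}
The hypothesis on $I(n)$ is used only in Proposition~\ref{prop:smallrank}. If
the conclusion of that proposition were known for all large $n$, with a fixed
$\varepsilon$, then the proof of Theorem~\ref{thm:main} would show that there
are finitely many cyclotomic levels. We have not proved this rank bound in
general.
\end{rem}

\end{document}
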